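\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\II{\mathbb I}
\newcommand\FF{\mathbb F}
\newcommand\NN{\mathbb N}
\newcommand\UU{\mathsf U}
\newcommand\El{\mathsf{El}}
\newcommand\Cond{\mathsf{Cond}}
\newcommand\cof{\mathsf{cof}}
\newcommand\const{\mathsf{const}}
\newcommand\triv{\mathsf{triv}}
\newcommand\coe{\mathsf{coe}}
\newcommand\hcom{\mathsf{hcom}}
\newcommand\com{\mathsf{com}}
\newcommand\nat{\mathsf{nat}}
\newcommand\Path{\mathsf{Path}}
\newcommand\Lift{\mathsf{Lift}}
\newcommand\Glue{\mathsf{Glue}}
\newcommand\unglue{\mathsf{unglue}}
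\newcommand\Cyl{\mathsf{Cyl}}
\newcommand\inn{\mathsf{in}}
\newcommand\out{\mathsf{out}}
\newcommand\elim{\mathsf{elim}}
\newcommand\refl{\mathsf{refl}}
\newcommand\cert{\mathsf{cert}}
\newcommand\up{{\uparrow}}
\newcommand\down{{\downarrow}}
\newcommand\pto{\rightsquigarrow}
\newcommand\can[1]{\llbracket#1\rrbracket}

\title{Path types as intensional identity types:\\ a regular cubical type theory with univalent universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cubical type theory makes univalence compute, but its path types are only axiomatic identity types: path induction reduces on reflexivity up to a path. The natural repair is regularity, the requirement that the Kan operations act trivially on constant input. It has been open since the first version of cubical type theory whether regularity can be combined with univalent universes while keeping the computational properties. We show that it can. We give a regular cubical type theory with a hierarchy of univalent universes, the circle and propositional truncation, and we prove canonicity and decidability of definitional equality. Its path types are intensional identity types.

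The construction rests on one new Kan operation, which chooses between the two ends of a path according to two conditions on terms. Unlike cofibrations, these conditions are never assumed in a context. We compute the operation at every type former, including the universes, where we use a collapsing mapping cylinder.
\end{abstract}

\section{Introduction and motivation}\label{sec:intro}

An identity type, or \(=\)-type, is \emph{intensional} if its computation rule is a definitional equality, and \emph{axiomatic} if the rule only holds propositionally. Otten and Spadetto \cite{OS} characterise the models of axiomatic \(=\)-types in terms of path categories. Their motivating example is cubical type theory \cite{CCHM}, in which a proof of equality is a function out of an interval \(\II\). This presentation makes function extensionality immediate and lets univalence compute \cite{Huber}. The price is that transport along a constant path is not the identity, so path types are only axiomatic \(=\)-types. This paper asks whether that price has to be paid.

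An early version of cubical type theory did not pay it. It imposed \emph{regularity}: coercion along a constant line of types is the identity, and the composite of a constant open box is its base. As recounted in \cite{SwanSep}, Licata found that the construction of a univalent universe does not respect these equations, and they were dropped. Cohen, Coquand, Huber and M\"ortberg end their paper by asking for a model in which path types and identity types coincide \cite{CCHM}. Swan \cite{SwanSep} excluded large classes of constructive presheaf models. He left open whether path types can serve as identity types in a univalent type theory with good computational properties \cite[Section~7]{SwanSep}. Each of the existing systems gives up one of three features:
\[\begin{array}{l|ccc}
\text{Theory} & \text{Path types} & \text{Univalence} & \text{Canonicity}\\ \hline
\text{De Morgan and Cartesian cubical \cite{CCHM,ABCFHL}} & \text{axiomatic} & \text{yes} & \text{yes}\\
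\text{XTT \cite{XTT}} & \text{intensional} & \text{no} & \text{yes}\\
\text{Arend \cite{Arend}} & \text{intensional} & \text{yes} & \text{no}
\end{array}\]
We define \emph{regular cubical type theory (RCTT)}, which has all three. It is given by finitely many constants and equations, schematic in the universe levels.

\begin{theorem}[Regularity]\label{thm:main}
RCTT has \(\Pi\)-, \(\Sigma\)- and path types, natural numbers, the circle, propositional truncation, and an infinite hierarchy of universes closed under these. Moreover:
\begin{enumerate}
\item coercion and composition are regular at every type, and path types are intensional \(=\)-types whose reflexivity terms are the constant paths;
\item every universe is univalent;
\item every closed term of type \(\NN\) is definitionally equal to a unique numeral;
\item definitional equality is decidable in every context, and so is type checking of fully annotated plain terms.
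\end{enumerate}
\end{theorem}
\noindent The \emph{plain} terms are those written with the usual primitives of cubical type theory. The computation rules also produce auxiliary terms, and the decision procedure for equality covers these as well.

\subparagraph*{Our contribution.}
The difficulty is the following. A composite in a universe is a type, and regularity says that it equals its base when the box is constant. The Kan operations of this type must then meet two requirements: they are trivial when their own input is constant, and they are those of the base when the box is constant. Each requirement is met by a natural formula, but the two formulas differ. One could reconcile them by declaring constancy to be a cofibration. That would put definitional equations among the hypotheses of a context, which amounts to equality reflection.

We keep both candidates as ordinary total terms, connect them by a path \(p\), and add an operation that chooses. Given conditions \(D\) and \(E\) such that \(p\) is constant when both hold, it returns \(p(0)\) if \(D\) holds and \(p(1)\) if \(E\) holds. This operation and homogeneous composition are instances of a single one, which we call a \emph{mean}. Our contribution has two parts.

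The first is that the system closes up. Since each universe is a type in the next one, we need means of \emph{types}, and these types need regular Kan operations in turn. We obtain them as subtypes of a mapping cylinder, and no further Kan operation is required.

The second is the metatheory. Regularity is a non-linear rule, so whether a term reduces depends on a definitional equality. We handle this by running one gluing argument twice. The first run shows that head forms are unique, and the second uses this to show that they exist hereditarily.

\subparagraph*{Related work.}
The standard way to obtain intensional \(=\)-types in cubical type theory is due to Swan \cite{SwanId}, see also \cite[Section~9.1]{CCHM}. It uses a second type former, whose elements are paths together with a cofibration on which they are constant. Semantic conditions under which exponentials by an interval model identity types are studied by Awodey \cite{Awodey} and by Awodey and Hua \cite{AH}. With classical logic one may take all monomorphisms as cofibrations, and then path types are identity types \cite{SwanSep}. So the issue is computation rather than consistency.

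Our result does not conflict with the impossibility theorems of \cite{SwanSep}. Those concern constructive and realizability presheaf models, where constancy of a path is undecidable. Our models are built classically, and we prove that constancy is decidable for syntax.

We reuse several known ideas. The division of the Kan structure into coercion and homogeneous composition, and the treatment of composition as a constructor of inductive types, come from \cite{AFH,CHM}. The coercion rules in Appendix~\ref{app:rules} adapt those of \cite{CCHM,CHM}. Choosing a point on a path according to two conditions is analogous to the use of halo functions in Str{\o}m's product theorem for cofibrations \cite{Strom}. Our gluing model follows \cite{Coquand,CHS,KHS} and, most closely, Sterling and Angiuli \cite{SA}, from whom we take the presentation in a logical framework and the reflection of neutral terms together with their locus of instability. Realignment is taken from Orton and Pitts \cite{OP}.

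\subparagraph*{Structure of the paper.}
Section~\ref{sec:syntax} presents the syntax and proves parts 1 and 2 of Theorem~\ref{thm:main}. Section~\ref{sec:means} develops means and cylinders, and Section~\ref{sec:universe} uses them to compute means of types. Section~\ref{sec:glue} builds the glued model, and Section~\ref{sec:decide} proves parts 3 and 4. The rules for the standard type formers are in Appendix~\ref{app:rules}. The metatheory is ZFC with Grothendieck universes \(\omega\in\mathcal V_0\in\mathcal V_1\in\cdots\).

\section{Syntax}\label{sec:syntax}

We present RCTT as a signature in a logical framework. The framework is extensional type theory with dependent sums and products, equality, a false proposition, and disjunction of propositions. A function out of \(P\vee Q\) is a pair of functions that agree on \(P\wedge Q\). We call the types of the framework \emph{sorts}. Its equality, written \(=\), is the definitional equality of RCTT. Derivability is recursively enumerable.

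The sort \(\II\) is a De Morgan algebra in which \(0\neq1\), and in which \(r\vee s=1\) implies that \(r=1\) or \(s=1\). A function on \(\II\) is a \emph{line}, and we write \(p:a\pto b\) for a line with ends \(a\) and \(b\).

Each element \(\varphi\) of the sort \(\FF\) of \emph{cofibrations} determines a proposition, also written \(\varphi\), and equivalent cofibrations are equal. Cofibrations include \(r=0\) and \(r=1\) and are closed under \(\wedge\), \(\vee\) and \(\forall i:\II\). This quantifier distributes over disjunctions of cofibrations.

For each \(n\) there is a sort \(\UU_n\) of types, and each \(A:\UU_n\) has a sort \(\El\,A\) of elements, usually written \(A\). There is a type \(\mathsf u_n:\UU_{n+1}\) with an isomorphism \(\El\,\mathsf u_n\cong\UU_n\), which we leave implicit. A \emph{context} is a list of declarations \(i:\II\) and \(x:A\) and of cofibrations.

For a cofibration \(\varphi\) let
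\[K_\varphi:=\{k:\II\mid k=0\vee\varphi\}.\]
A function \(u\) on \(K_\varphi\) is a \emph{box}. It consists of a base \(a=u(0)\) and a line \(p\) that starts at \(a\) and is defined on \(\varphi\); we write \(u=(a;p)\). It is \emph{constant} if \(u(k)=u(0)\) for all \(k\). Lines are the boxes with \(\varphi=\top\). The sort \(K_\varphi\) is closed under the interpolation
\[[k,k']_t:=(\neg t\wedge k)\vee(t\wedge k')\vee(k\wedge k'),\]
which satisfies \([k,k']_0=k\), \([k,k']_1=k'\) and \([k,k]_t=k\).

\begin{definition}[Condition]
Each element \(D\) of the sort \(\Cond\) of \emph{conditions} determines a proposition, also written \(D\). There are constants forming the conditions
\[\cof(\varphi),\qquad D\wedge E,\qquad D\vee E,\qquad \forall_{k:K_\varphi}D(k),\qquad \const(u),\]
where \(u\) is a box in \(\El\,A\), \(\UU_n\) or \(\Cond\). Axioms state that each of these holds if and only if the proposition that it names holds.
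\end{definition}
\noindent Equivalent conditions need not be equal, and a context cannot assume a condition.

\begin{definition}[Selector]
A \emph{selector} \(\sigma=(\varphi,D_0,D_1)\) consists of a cofibration and two conditions. It \emph{selects} \(k:K_\varphi\) if \(k=0\wedge D_0\) or \(k=1\wedge D_1\). A box \(u\) on \(K_\varphi\) is \emph{admissible} if \(D_0\wedge D_1\) implies that \(u\) is constant. A point \(k\) is \emph{good} for \(u\) if \(k\) is selected or \(u\) is constant. The existence of a good point is expressed by the condition
\[\triv_\sigma(u):=D_0\vee(\cof(\varphi)\wedge D_1)\vee\const(u).\]
\end{definition}
\noindent If \(k\) and \(k'\) are both good for an admissible box \(u\), then \(k=k'\) or \(u\) is constant.

\begin{definition}[Kan operations]
For a line of types \(A\) we have a \emph{coercion} \(\coe_A:A(0)\to A(1)\). For a selector \(\sigma\) and an admissible box \(u\) in a type \(A\) we have a \emph{mean} \(\mu^\sigma u:A\), also written \(\mu^\sigma k.\,u(k)\). They satisfy two laws:
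\begin{align}
\coe_A(a)&=a&&\text{if \(A\) is constant},\tag{C}\label{law:C}\\
\mu^\sigma u&=u(k)&&\text{if \(k\) is good for \(u\)}.\tag{M}\label{law:M}
\end{align}
\end{definition}
\noindent Two means have their own names:
\[\hcom^\varphi(a;p):=\mu^{(\varphi,\bot,\top)}(a;p),\qquad\qquad \nu^{D,E}(p):=\mu^{(\top,D,E)}p.\]
The first is regular homogeneous composition. It is defined for all boxes, equals \(p(1)\) on \(\varphi\), and equals \(a\) if the box is constant. The second is defined if \(p\) is constant on \(D\wedge E\). It equals \(p(0)\) on \(D\) and \(p(1)\) on \(E\).

For a box of types \(A\) and points \(k,k'\) let \(\coe_A^{k\to k'}:=\coe_{t.A([k,k']_t)}\). This is the identity if \(k=k'\) or \(A\) is constant. For a line of types \(A\) and a dependent box \(u(k):A(k)\) let
\[\com^\varphi_A(u):=\hcom^\varphi\big(\lambda k.\,\coe_A^{k\to1}u(k)\big).\]
This equals \(u(1)\) on \(\varphi\), and equals \(u(0)\) if \(A\) and \(u\) are constant. Concatenation is defined by \((p\cdot q)(i):=\hcom^{i=0\vee i=1}(p(i);[i=0\mapsto\lambda k.\,p(0),\ i=1\mapsto q])\). It is constant if \(p\) and \(q\) are.

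There are two kinds of type formers. The \emph{negative} ones are \(\Pi\), \(\Sigma\), \(\Path\), \(\Lift\), \(\Glue\) and the means in a universe. The elements of each are specified by an isomorphism of sorts. The \emph{inductive} ones are \(\NN\), the circle \(\mathsf S^1\), the truncation \(\|A\|\), and the cylinders of Section~\ref{sec:means}. The signature consists of this section together with the rules in Sections~\ref{sec:means} and~\ref{sec:universe} and Appendix~\ref{app:rules}.

A term is \emph{plain} if its only means are instances of \(\hcom\), and it uses neither cylinders nor the isomorphism for means of types. Every side condition in the typing of a plain term is an equation or a cofibration in a context.

\begin{proposition}\label{prop:J}
Path types are intensional \(=\)-types, and every universe is univalent.
\end{proposition}
\begin{proof}
Let \(\refl(a):=\lambda i.\,a\). Given a family \(C(x,p)\) over \(x:A\) and \(p:a\pto x\), and given \(d:C(a,\refl(a))\), put
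\[\mathsf{ind}^=_d(p):=\coe_{i.\,C(p(i),\,\lambda j.p(i\wedge j))}(d).\]
For \(p=\refl(a)\) the line is constant, so \(\mathsf{ind}^=_d(\refl(a))=d\) by \eqref{law:C}.

In \cite[Section~7.2]{CCHM}, univalence is derived for a universe closed under \(\Glue\). The derivation uses the rules for the elements of \(\Pi\), \(\Sigma\), \(\Path\) and \(\Glue\), and a composition operation with its boundary equation. It uses no type-directed equation for composition, so it applies to \(\com\).
\end{proof}
\noindent In the terminology of \cite{OS}, the contexts of term variables thus form a strict display map category in which the path types are strictly stable intensional \(=\)-types.

\section{Means and cylinders}\label{sec:means}

We use the following observation without comment. If \(u\) is admissible and the box \(z\) is constant whenever \(u\) is, then \(z\) is admissible and every point that is good for \(u\) is good for \(z\).

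\begin{lemma}[Basic homotopies]\label{lem:basic}
Let \(u\) be an admissible box in \(A\).
\begin{enumerate}
\item For each \(k\) there is a line \(\langle u\rangle_k:u(k)\pto\mu^\sigma u\), which is constant if \(k\) is good.
\item For \(g:A\to A'\) there is a line \(\nat(g,u):\mu^\sigma(g\circ u)\pto g(\mu^\sigma u)\), which is constant if \(\triv_\sigma(u)\) holds.
\item Let \(F\) be a family over \(A\) and \(v(k):F(u(k))\), with \((u,v)\) admissible. There is a \emph{dependent mean} \(\tilde\mu^\sigma(u,v):F(\mu^\sigma u)\), which equals \(v(k)\) if \(k\) is good for \((u,v)\).
\end{enumerate}
\end{lemma}
\begin{proof}
Define
\begin{gather*}
\langle u\rangle_k(t):=\mu^\sigma k'.\,u([k,k']_t),\qquad
\nat(g,u)(t):=\mu^\sigma k.\,g(\langle u\rangle_k(t)),\\
\tilde\mu^\sigma(u,v):=\mu^\sigma k.\,\coe_{t.F(\langle u\rangle_k(t))}\,v(k).
\end{gather*}
The ends are as claimed, because the mean of a constant box is its value. If \(k\) is selected, then \(\langle u\rangle_k(t)=u([k,k]_t)=u(k)\). If \(u\) is constant, then \(\langle u\rangle_k(t)=u(0)\) for all \(k\) and \(t\). This proves the first claim and shows that the other two boxes are admissible. The remaining claims follow from \eqref{law:M} and \eqref{law:C}.
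\end{proof}

At an inductive type, means behave like additional constructors. The eliminator has one method for each proper constructor, subject to the same equations as the constructors, and it has the usual computation rules. On means, the eliminator and the coercion along a line of parameters satisfy
\begin{equation}\label{eq:indmean}
\elim(\mu^\sigma u)=\tilde\mu^\sigma(u,\elim\circ u),\qquad\qquad \coe(\mu^\sigma u)=\mu^\sigma(\coe\circ u).
\end{equation}

\begin{definition}[Cylinder]
For a box \(B:K_\varphi\to\UU_n\), the \emph{cylinder} \(\Cyl(B):\UU_n\) is the inductive type with a constructor \(\inn(k,x)\), for \(k:K_\varphi\) and \(x:B(k)\), and the equation
\[\inn(k,x)=\inn(0,x)\qquad\text{if \(B\) is constant.}\]
\end{definition}
\noindent The purpose of the cylinder is to contain all the types \(B(h)\) as strong deformation retracts at once.

\begin{lemma}[Retractions]\label{lem:retract}
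For \(h:K_\varphi\) there are a map \(\rho_h:\Cyl(B)\to B(h)\) and lines \(\kappa_h(y):y\pto\inn(h,\rho_hy)\) such that:
\begin{enumerate}
\item \(\rho_h\,\inn(h,x)=x\), and \(\kappa_h(\inn(h,x))\) is constant;
\item if \(B\) is constant, then \(\rho_h\) and \(\kappa_h\) do not depend on \(h\).
\end{enumerate}
\end{lemma}
\begin{proof}
Use the eliminator twice, with the methods
\[\rho_h\,\inn(k,x):=\coe_B^{k\to h}x,\qquad
\kappa_h(\inn(k,x))(t):=\inn\big([k,h]_t,\ \coe_B^{k\to[k,h]_t}x\big).\]
For \(k=h\) these are \(x\) and \(\inn(h,x)\), which gives the first claim. If \(B\) is constant they are \(x\) and \(\inn(0,x)\). In that case they do not depend on \(k\), as the eliminator requires. Neither they nor the motives depend on \(h\), which gives the second claim.
\end{proof}

It remains to coerce \(\inn(k,x)\) along a line of parameters \((\varphi(i),B(i))\). Write \(\forall\varphi\) for \(\forall i.\,\varphi(i)\). Constancy of this line is expressed by the condition
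\begin{equation}\label{eq:R}
R:=\const(i.\,\cof(\varphi(i)))\ \wedge\ \forall_{k:K_{\forall\varphi}}\const(i.\,B(i,k)).
\end{equation}
For \(t:K_{\forall\varphi}\), the point \(k\wedge t\) lies in every \(K_{\varphi(i)}\). The rule is
\begin{equation}\label{eq:coein}
\coe(\inn(k,x))=\mu^{(\forall\varphi,\ \const(B(0)),\ R)}\,t.\ \inn\big(k\wedge t,\ \coe_{i.B(i,k\wedge t)}\,\coe_{B(0)}^{k\to k\wedge t}x\big).
\end{equation}

\begin{lemma}\label{lem:coein}
The right-hand side of \eqref{eq:coein} is well defined. It does not depend on \(k\) if \(B(0)\) is constant, and it equals \(\inn(k,x)\) if \(R\) holds.
\end{lemma}
\begin{proof}
Call the box \(w\). If \(B(0)\) is constant and \(R\) holds, then \(w(t)=\inn(k\wedge t,x)=\inn(0,x)\), so \(w\) is admissible. If \(B(0)\) is constant, the mean is \(w(0)=\inn(0,\coe_{i.B(i,0)}x)\).

Now assume \(R\). We know that \(k=0\) or \(\varphi(0)\). In the first case \(w\) is constant with value \(\inn(0,x)\). In the second case \(\forall\varphi\) holds and \(1\) is selected, so the mean is \(w(1)=\inn(k,x)\).
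\end{proof}

\section{Means of types}\label{sec:universe}

Let \(B\) be a box in \(\UU_n\) that is admissible for \(\sigma=(\varphi,D_0,D_1)\). Since \(\mathsf u_n\) is a type, we have \(\mu^\sigma B:\UU_n\), and \(\mu^\sigma B=B(k)\) for good \(k\). In this section we specify its elements and compute its Kan operations. Put \(Y:=\Cyl(B)\) and
\[M:=\{y:Y\mid y=\inn(k,\rho_ky)\text{ for every \(k\) that is good for \(B\)}\}.\]
If \(k\) is good, then \(\inn(k,-):B(k)\to M\) is a bijection with inverse \(\rho_k\), and it does not depend on the choice of \(k\). This follows from Lemma~\ref{lem:retract}, because two good points are equal or \(B\) is constant.

\begin{definition}[Elements of a mean]
The signature contains an isomorphism \(\out:\El(\mu^\sigma B)\cong M\), with the equation \(\out(x)=\inn(k,x)\) for good \(k\).
\end{definition}
\noindent We leave this isomorphism implicit. The computation rules for \(\mu^\sigma B\) state that its means and coercions are the operations \eqref{eq:meanM} and \eqref{eq:coeM} below. Their right-hand sides only use the Kan operations of \(Y\), of the \(B(k)\), and of path types of \(Y\).

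\begin{proposition}[Means]\label{prop:meanM}
For a selector \(\tau\) and a \(\tau\)-admissible box \(q\) in \(M\), there is an element \(\mu^\tau_Mq\) of \(M\) such that:
\begin{enumerate}
\item if \(l\) is good for \(q\), then \(\mu^\tau_Mq=q(l)\);
\item if \(k\) is good for \(B\), then \(\mu^\tau_Mq=\inn(k,\mu^\tau(\rho_k\circ q))\).
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the following lines in \(Y\):
\[\alpha(t):=\mu^\sigma k.\,\mu^\tau l.\,\kappa_k(q(l))(t),\qquad
\beta(t):=\mu^\sigma k.\,\nat(\inn(k,-),\rho_k\circ q)(t).\]
By Lemma~\ref{lem:retract}, the boxes in \(k\) are constant when \(B\) is, so they are admissible. The lines are composable:
\[\mu^\tau q\ \overset\alpha\pto\ \mu^\sigma k.\,\mu^\tau l.\,\inn(k,\rho_kq(l))\ \overset\beta\pto\ \mu^\sigma k.\,\inn(k,\mu^\tau(\rho_k\circ q)).\]
Since \(\alpha\cdot\beta\) is constant when both factors are, we may define
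\begin{equation}\label{eq:meanM}
\mu^\tau_Mq:=\nu^{\const(\beta),\,\const(\alpha)}(\alpha\cdot\beta).
\end{equation}

If \(l\) is good for \(q\), then \(\beta\) is constant by Lemma~\ref{lem:basic}. So \eqref{eq:meanM} equals \(\alpha(0)=q(l)\).

If \(k\) is good for \(B\), then \(\alpha(t)=\mu^\tau l.\,\kappa_k(q(l))(t)\). Every \(q(l)\) lies in the image of \(\inn(k,-)\), so \(\alpha\) is constant by Lemma~\ref{lem:retract}. So \eqref{eq:meanM} equals \(\beta(1)=\inn(k,\mu^\tau(\rho_k\circ q))\). This also shows that \eqref{eq:meanM} lies in \(M\).
\end{proof}

Now let \(\ell=(\sigma(i),B(i))\) be a line of such data, with cylinders \(Y(i)\) and subsorts \(M(i)\). Let \(\forall\sigma\) be the selector obtained by quantifying each entry of \(\sigma(i)\) over \(i\).

\begin{proposition}[Coercion]\label{prop:coeM}
There is a map \(\coe_\ell:M(0)\to M(1)\) such that:
\begin{enumerate}
\item if \(\ell\) is constant, then \(\coe_\ell\,x=x\);
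\item if \(\forall\sigma\) selects \(k\), or if \(k=0\) and every \(B(i)\) is constant, then
\[\coe_\ell\,x=\inn(k,\coe_{i.B(i,k)}\,\rho_kx).\]
\end{enumerate}
\end{proposition}
\begin{proof}
For a single pair \((\sigma,B)\) and \(y:Y\), put
\[\theta^\sigma(y):=\mu^\sigma k.\,\inn(k,\rho_ky),\qquad \delta^\sigma(y)(t):=\mu^\sigma k.\,\kappa_k(y)(t).\]
Then \(\theta^\sigma(y)\) lies in \(M\) and \(\delta^\sigma(y):y\pto\theta^\sigma(y)\). This line is constant if \(y\) lies in \(M\) and \(\triv_\sigma(B)\) holds.

Our first candidate for the coercion is
\[c_\ell(x):=\theta^{\sigma(1)}\big(\mu^{\forall\sigma}k.\ \inn(k,\coe_{i.B(i,k)}\,\rho_kx)\big).\]
The inner box is constant if every \(B(i)\) is, so it is admissible. The element \(c_\ell(x)\) lies in \(M(1)\). It also satisfies the equation in 2: such a \(k\) is good both for the inner box and for \(B(1)\), and \(\theta^{\sigma(1)}\) then fixes the image of \(\inn(k,-)\).

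Our second candidate is \(\coe_Yx\), which satisfies 1. We connect the two candidates, starting with the case where \(\ell\) is constant with value \((\sigma,B)\). Then \(\forall\sigma\) and \(\sigma\) have the same cofibration and select the same points, and \(c_\ell(x)=\theta^\sigma\theta^{\forall\sigma}(x)\). So we have a line
\[\varepsilon_\ell:=\delta^{\forall\sigma}(x)\cdot\delta^\sigma(\theta^{\forall\sigma}x)\ :\ x\pto c_\ell(x),\]
and it is constant if \(\triv_\sigma(B)\) holds.

For general \(\ell\) let \(\ell_t(i):=\ell(i\wedge t)\), so that \(\ell_0\) is constant and \(\ell_1=\ell\). Put
\[p:=\coe_{t.\,\Path_{Y(t)}(\coe_Y^{0\to t}x,\ c_{\ell_t}(x))}(\varepsilon_{\ell_0})\ :\ \coe_Yx\pto c_\ell(x).\]
Let \(R'\) be the conjunction of \eqref{eq:R} with \(\const(D_0)\) and \(\const(D_1)\). It holds if and only if \(\ell\) is constant. In that case \(p=\varepsilon_\ell\) by \eqref{law:C}. Hence \(p\) is constant on \(R'\wedge\triv_{\sigma(1)}(B(1))\), and we may define
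\begin{equation}\label{eq:coeM}
\coe_\ell\,x:=\nu^{R',\ \triv_{\sigma(1)}(B(1))}(p).
\end{equation}
If \(\ell\) is constant, this is \(p(0)=x\). If \(B(1)\) has a good point, it is \(c_\ell(x)\). The latter shows that \eqref{eq:coeM} lies in \(M(1)\) and satisfies 2.
\end{proof}

\section{Computability structures}\label{sec:glue}

From now on we reason about the syntax from the outside, always up to definitional equality.

\subsection{Stages and forms}

A \emph{stage} \(\Psi\) is a context consisting of interval variables followed by term variables. A morphism \(f:\Psi'\to\Psi\) is a well-typed substitution given by elements of the free De Morgan algebra on the interval variables of \(\Psi'\), and by term variables of \(\Psi'\). We write \(a\cdot f\) for restriction, and \((\Psi,i)\) for \(\Psi\) with one more interval variable. An object at \((\Psi,i)\) is \emph{constant in \(i\)} if it is a restriction along the projection to \(\Psi\).

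A \emph{term} is an element of \(\El\,A\), \(\UU_n\) or \(\Cond\) at a stage. The arguments of the constants of the signature, other than proofs of side conditions, are called \emph{parameters}. A parameter may bind interval variables, term variables and cofibrations. Its \emph{instances} are obtained by restricting it to some stage and applying it to interval elements, term variables and true cofibrations of that stage. So an instance is a term, an interval element or a cofibration.

\begin{definition}[Spine and form]
A \emph{spine} is a well-typed formal expression generated by
\[s::=x\mid s\,a\mid\mathsf{fst}\,s\mid\mathsf{snd}\,s\mid s\,r\mid\mathsf{lower}\,s\mid\unglue\,s\mid\out\,s\mid\elim\,s\mid\coe_{T(p)}\,s\mid\coe_{i.s}\,a.\]
Here \(T(p)\) is a line of cylinders or truncations with parameters \(p\). In the last case \(s\) is a spine at \((\Psi,i)\) that denotes a type. A \emph{form} is a formal expression of one of the following kinds:
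\begin{itemize}
\item a type former, a mean in a universe, or a constant of \(\Cond\), applied to parameters;
\item at a negative type, the introduction map applied to parameters;
\item at an inductive type, a constructor or a mean applied to parameters;
\item at an inductive type or a universe, a spine;
\item at a type denoted by a spine \(s\), a pair \((s;s')\) with \(s'\) a spine, or a pair \((s;\mu^\sigma u)\).
\end{itemize}
For constant \(B\) we count \(\inn^\circ(x):=\inn(0,x)\) as a constructor of its own. Spines and forms record all their parameters, including those of the types involved. Parameters are taken up to definitional equality, but the expression itself is not. We write \(|h|\) for the term denoted by \(h\), and call \(h\) a form \emph{of} \(|h|\).
\end{definition}

\begin{definition}[Reducible]\label{def:red}
A spine or form is \emph{reducible} if it contains a reducible spine, or if its outermost operation is:
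\begin{itemize}
\item \(s\,r\), \(\mathsf{loop}(r)\) or \(\mathsf{sq}(x,y,r)\), where \(r=0\) or \(r=1\);
\item \(\Glue\), its introduction map or \(\unglue\), where the cofibration holds;
\item a mean, or the introduction map or \(\out\) for a mean of types, where \(\triv\) holds;
\item \(\inn(k,x)\), where \(B\) is constant;
\item \(\coe_{T(p)}\,s\), where \(p\) is constant, or \(\coe_{i.s}\,a\), where \(s\) is constant in \(i\).
\end{itemize}
Reducibility is stable under restriction, so \(\partial h:=\{f\mid h\cdot f\text{ is reducible}\}\) is a sieve.
\end{definition}

\subsection{The glued model}

A \emph{glued sort} is a sort together with a set of \emph{evidence} for each of its elements at each stage, with functorial restriction maps. Glued sorts form a model of the framework that lies over the syntax. This is the usual gluing construction \cite{Coquand,KHS,SA}, and it works as follows.
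\begin{itemize}
\item Evidence for a pair is a pair of pieces of evidence.
\item Evidence for a function is a natural operation that, after any restriction, sends evidence for an argument to evidence for the value.
\item A proof of an equation has evidence if the two sides carry the same evidence.
\item A proof of a disjunction has evidence if one of the disjuncts has a proof with evidence. Falsity has no evidence.
\end{itemize}
We say that a proposition holds \emph{in the model} at a stage if it has a proof with evidence. Sections~\ref{sec:means} and~\ref{sec:universe} and Appendix~\ref{app:rules} only reason in the framework, so they also apply in this model.

Evidence for \(r:\II\) is an element of the free De Morgan algebra that denotes \(r\). Hence, by the Yoneda lemma, a line in a glued sort at \(\Psi\) is the same as an element at \((\Psi,i)\).

Evidence for \(\varphi:\FF\) is an element of the face lattice of \cite{CCHM} that denotes \(\varphi\), that is, a disjunction of conjunctions of atoms \(i=0\) and \(i=1\). A proof of \(\varphi\) has evidence if this element is \(\top\). The quantifier \(\forall i\) deletes the disjuncts that mention \(i\). The axioms for \(\II\) and \(\FF\) hold because \(\top\) is join-irreducible and a face formula is determined by the substitutions that make it \(\top\).

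A \emph{certificate} for a term \(a\) at \(\Psi\) is a choice of a form of \(a\cdot f\) for each \(f:\Psi'\to\Psi\), with no compatibility requirement. Certificates restrict by reindexing. Given a form \(h\), a sieve \(\Phi\), and a certificate \(e\) for \(|h|\) defined on \(\Phi\), let \(\cert(h,\Phi,e)\) agree with \(e\) on \(\Phi\) and choose \(h\cdot f\) for \(f\notin\Phi\). We write \(\cert(h)\) if \(\Phi\) is empty. The construction below only uses that \(\cert\) is natural and extends \(e\).

Evidence for a condition \(D\) is a certificate together with a sieve on which \(D\) holds. A proof of \(D\) has evidence exactly on this sieve. Each constant of \(\Cond\) acts by \(\cert(h)\), for the evident form \(h\), and by the sieve where the proposition that it names holds in the model.

\begin{definition}[Computability structure]
A \emph{structure} on a type \(A:\UU_n\) at \(\Psi\) consists of a certificate for \(A\) and the following data, natural in \(\Psi'\):
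\begin{itemize}
\item for \(f:\Psi'\to\Psi\), a \(\mathcal V_n\)-small set of evidence for each term of \(A\cdot f\);
\item an action of the means on evidence that satisfies \eqref{law:M};
\item for \(f:(\Psi',i)\to\Psi\), an action of \(\coe_{i.A\cdot f}\) on evidence, which is the identity if \(f\) is constant in \(i\);
\item \emph{reflection}: for a spine \(s\) of type \(A\cdot f\), a sieve \(\Phi\), and evidence \(e\) for \(|s|\) on \(\Phi\), evidence \(\up(s,\Phi,e)\) for \(|s|\) that extends \(e\);
\item \emph{reification}: a map \(\down\) from evidence for a term to certificates for that term.
\end{itemize}
\end{definition}

Evidence for a type is a structure on it, and evidence for its elements is given by that structure. This interprets \(\mu\) and \(\coe\) with their laws: a line of structures is a structure at \((\Psi,i)\), and we coerce along \(f=1\). To interpret a type former, it suffices to give the data above naturally in its parameters, with a coercion along lines of parameters that is the identity on constant lines.

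We also use \emph{realignment}. Suppose that a presheaf is isomorphic to another one on a part of its base that is closed under restriction. Then we can replace it by an isomorphic presheaf that is equal to the other one on that part, by changing its values there. This step uses excluded middle.

\begin{proposition}\label{prop:model}
The glued model extends to the whole signature.
\end{proposition}
\begin{proof}
In each case \(h\) is the evident form of the type or element under discussion. We write \([e,e']\) for partial evidence on a union of two sieves.

\emph{The types \(\Pi\), \(\Sigma\), \(\Path\) and \(\Lift\).} Evidence is transported along the defining isomorphism. The Kan operations are given by the computation rules, and they satisfy the laws by Lemma~\ref{lem:standard}. Types and elements get the certificate \(\cert(h)\). Reflection \(z=\up(s,\Phi,e)\) is defined by
\begin{gather*}
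z(a):=\up(s\,a,\Phi,e(a)),\qquad \mathsf{fst}\,z:=\up(\mathsf{fst}\,s,\Phi,\mathsf{fst}\,e),\\
z(r):=\up(s\,r,\ \Phi\vee r=0\vee r=1,\ [e(r),a_0,a_1]),
\end{gather*}
where \(a_0\) and \(a_1\) are the ends of the path type. The cases \(\mathsf{snd}\) and \(\mathsf{lower}\) are like \(\mathsf{fst}\).

\emph{Glue types and means of types.} Here the structure must equal a given structure \(X\) on a sieve \(S\). For \(\Glue(\varphi,T,w,A)\) we have \(S=\varphi\) and \(X=T\). For \(\mu^\sigma B\) we have \(S=\triv_\sigma(B)\) and \(X=B(k)\) for a good \(k\). Transport evidence along the defining isomorphism, and realign it to \(X\) on \(S\).

The Kan operations are given by the computation rules. They satisfy the laws and agree with those of \(X\) on \(S\), by Lemma~\ref{lem:standard} and Propositions~\ref{prop:meanM} and~\ref{prop:coeM}. For the last of these, note that if \(\triv\) holds in the model at a stage, then one of its three disjuncts does. That disjunct then holds along every line into the stage.

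The certificate of the type is \(\cert(h,S,e)\), where \(e\) is the certificate of \(X\). Reification is \(\down x:=\cert(h,S,\down_Xx)\). To reflect, let \(z_0:=\up_X(s,\Phi,e)\) on \(S\), and let \(z\) be the element that equals \(z_0\) on \(S\) and satisfies
\[o(z)=\up(o\,s,\ \Phi\vee S,\ [o(e),o(z_0)]),\]
where \(o\) is \(\unglue\) or \(\out\). Such an element exists because the defining subsort only imposes a constraint on \(S\).

\emph{Inductive types.} Evidence is generated freely by the constructors, the means, and an operation \(\up(s,\Phi,e)\). The relations are the equations of the constructors, the law \eqref{law:M}, and \(\up(s,\Phi,e)=e\) on \(\Phi\). This is a quotient inductive family in a presheaf category, that is, the initial model of an essentially algebraic theory with small arities. So it is small, it is generated in a transfinite sequence of steps, and it admits dependent recursion with parameters.

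Reification is defined by recursion. A generator with form \(h\) goes to \(\cert(h,S,\down y)\). Here \(S\) is the sieve on which its relation applies, and \(y\) is the element that it equals there. For \(\inn(k,x)\) we take \(S=\const(B)\) and \(\down y=\cert(\inn^\circ(x))\).

For coercion along a line of parameters \(p\), let \(R\) be the sieve where \(p\) is constant in the model. We define \(\coe\,y\) by recursion, together with the property that \(\coe\,y=y\) on \(R\). On constructors and means we use the computation rules. They respect the relations and preserve the property, by Lemma~\ref{lem:coein} in the case of \(\inn\) and directly in the other cases. For \(z=\up(s,\Phi,e)\) we put
\[\coe\,z:=\up(\coe_{T(p)}\,s,\ \Phi\vee R,\ [\coe\,e,z]).\]
This completes the structure. The eliminator is then defined by its computation rules and by \(\elim\,z:=\up(\elim\,s,\Phi,\elim\,e)\). It respects \eqref{law:M} by Lemma~\ref{lem:basic}.

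\emph{Universes.} Evidence for an element of \(\mathsf u_n\) is a structure. Means were constructed above, coercion is the identity, and reification returns the certificate of the structure. It remains to reflect a spine \(s\), given a structure \(X\) on \(|s|\) over a sieve \(\Phi\).

Let evidence for \(a:|s|\) be a pair \((c,x)\), where \(c\) is a certificate for \(a\), and \(x\) is evidence in \(X\), defined on \(\Phi\), with \(\down_Xx=c\). Realign this to \(X\) on \(\Phi\). Reification returns \(c\). The certificate of the type is \(\cert(s,\Phi,e)\), where \(e\) is that of \(X\). The mean of a box \(u\) and the reflection of \((s',\Phi',e')\) are the pairs given by
\begin{align*}
x&:=\mu_X^\sigma u,& c&:=\cert\big((s;\mu^\sigma u),\ \Phi\vee\triv_\sigma(u),\ [\down_Xx,\down u(k)]\big),\\
x&:=\up_X(s',\Phi',e'),& c&:=\cert\big((s;s'),\ \Phi\vee\Phi',\ [\down_Xx,\down e']\big),
\end{align*}
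where \(k\) is a good point. Finally, given a line of triples \((s,\Phi,X)\), let \(R\) be the sieve where it is constant, and put
\[\coe\,a:=\up\big(\coe_{i.s}\,a,\ (\forall i.\Phi)\vee R,\ [\coe_Xa,a]\big).\]
In these three definitions, the two pieces of partial data agree on the overlap by the laws for \(X\). The resulting operations satisfy the laws and restrict to those of \(X\) on \(\Phi\).

The type formers are treated in the following order: first \(\Pi\), \(\Sigma\), \(\Path\) and \(\Lift\), then the inductive types, then \(\Glue\) and means of types, and then universes. Each step only uses earlier ones. The computation rules hold because we used them as definitions.
\end{proof}

\begin{remark}\label{rem:sieves}
In every use of \(\cert(h,S,-)\) or \(\up(h,S,-)\) above, the sieve \(S\) follows Definition~\ref{def:red}. It is the union of the sieves that came with the spines inside \(h\), and the sieve where the clause for the outermost operation of \(h\) holds in the model.
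\end{remark}

\subsection{Uniqueness of forms}

The syntax is the initial model, so Proposition~\ref{prop:model} assigns evidence to an element once evidence is chosen for its variables. At a stage, let each interval variable be its own evidence, and give each term variable \(x\) the evidence \(\up(x,\emptyset)\). Every element \(a\) at a stage then has \emph{canonical evidence} \(\can a\). This assignment is natural and commutes with all operations. Applying it to proofs, we see:
\begin{quote}
\((*)\) A proposition holds in the syntax at a stage if and only if it holds in the model for the canonical evidence.
\end{quote}
In particular, if a disjunction holds at a stage, then so does one of its disjuncts. Canonical evidence also shows that every interval element is denoted by a unique element of the free De Morgan algebra, and every cofibration by a unique face formula.

\begin{theorem}[Uniqueness]\label{thm:unique}
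A term has at most one irreducible form.
\end{theorem}
\begin{proof}
We first show by induction on a spine \(s\) that \(\can{|s|}=\up(s,\partial s,e)\), where \(e\) is the restriction of \(\can{|s|}\) to \(\partial s\). For a variable this is the definition. In the construction above, each operation that extends a spine sends a reflected spine to the reflection of the extended spine. The new sieve is \(\partial\) of the extended spine, by Remark~\ref{rem:sieves} and \((*)\). In the case of \(\coe_{i.s}\) we also use that, by naturality, the triple \((s,\partial s,e)\) is constant in \(i\) exactly when \(s\) is.

Now let \(h\) be any form. Canonical evidence commutes with the operations, so the construction gives \(\down\can{|h|}=\cert(h,\partial h,e)\) for some \(e\), again by Remark~\ref{rem:sieves} and \((*)\). If \(h\) is irreducible, then this certificate chooses \(h\) at the identity morphism. So \(h\) is determined by \(|h|\).
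\end{proof}

\begin{corollary}\label{cor:const}
Let \(h\) be an irreducible form at \((\Psi,i)\). If \(|h|\) and its sort are constant in \(i\), then so is \(h\).
\end{corollary}
\begin{proof}
The restrictions \(h(i)\) and \(h(j)\) to \((\Psi,i,j)\) are irreducible, because both restrict back to \(h\). They denote the same term, so they are equal. Now substitute \(0\) for \(j\).
\end{proof}

\section{Canonicity and decidability}\label{sec:decide}

\begin{definition}[Normal]
The \emph{normal} terms form the least set with the following closure property. A term \(a\) at \(\Psi\) is normal if, for every \(f:\Psi'\to\Psi\), the term \(a\cdot f\) has an irreducible form with normal parameters. Here a parameter is normal if all terms among its instances are normal.
\end{definition}
\noindent This inductive definition gives each normal term an ordinal \emph{rank}. Restriction preserves normality and does not raise the rank. The instances of the parameters of the irreducible form have smaller rank.

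The model above does not yet show that all terms are normal. A term can have several pieces of evidence, so a line may be constant in the syntax without being constant in the model. Theorem~\ref{thm:unique} allows us to remove this discrepancy. We call a family of glued sorts \emph{discrete} if every line in one of its fibres that is constant in the syntax is also constant in the model.

\begin{theorem}[Normalisation]\label{thm:normal}
Every term is normal.
\end{theorem}
\begin{proof}
We repeat the construction of Proposition~\ref{prop:model} with four changes.
\begin{enumerate}
\item[(a)] A term has a unique certificate if it is normal, and none otherwise.
\item[(b)] The operations \(\cert(h,\Phi,e)\) and \(\up(h,\Phi,e)\) are only provided if \(\Phi=\partial h\) and the parameters of \(h\) are normal.
\item[(c)] The sieve in the evidence for a condition \(D\) must be the sieve of all morphisms on which \(D\) holds.
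\item[(d)] A structure \(X\) on \(A\) at \(\Psi\) must have discrete evidence. Moreover, for \(f:(\Psi',i)\to\Psi\), the structure \(X\cdot f\) must be constant in \(i\) whenever the type \(A\cdot f\) is.
\end{enumerate}
The operation \(\cert\) of (b) exists. Indeed, for \(f\in\partial h\) the term \(|h|\cdot f\) is normal by \(e\), and otherwise \(h\cdot f\) is an irreducible form with normal parameters. We check in four steps that the construction respects the changes.

\emph{Step 1: the sorts of parameters are discrete.} An element of \(\II\), \(\FF\) or \(\Cond\) has at most one piece of evidence. The sorts \(\UU_n\) and \(\El\,A\) are discrete by (d). Discreteness clearly passes to subsorts and dependent sums.

It also passes to products with discrete codomain. Let \(g\) be a line of functions that is constant in the syntax. For an argument \(a\) with evidence at a later stage and a fresh variable \(j\), the line \(g(j)(a)\) is constant in the syntax, and hence in the model. Every value \(g(r)(a)\) is a restriction of this line, so it does not depend on \(r\).

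\emph{Step 2: the new families of evidence are discrete.} For negative types and for reflected types this follows from Step~1. For an inductive type, let \(y\) be evidence at \((\Psi,i)\), in a constant fibre, for a term that is constant in \(i\). We use induction on the step at which \(y\) is generated, for all stages at once. Write \(y\) as a generator, with form \(h\), applied to elements that were generated earlier.

Suppose that \(h\) is reducible. Then the corresponding relation applies in the model. For a mean of a box that is constant in the syntax, this follows from the induction hypothesis, and in the other cases from Step~1, (b) and (c). So \(y\) was generated earlier, or it equals \(\mathsf{base}\) or \(\inn^\circ(x)\), whose forms are irreducible.

Suppose that \(h\) is irreducible. By Corollary~\ref{cor:const}, it is constant in \(i\), and so are its parameters and \(\partial h\). The evidence for the non-recursive arguments is then constant by Step~1. The evidence for the recursive arguments, including the partial evidence of a reflected spine, is constant by the induction hypothesis, applied pointwise as in Step~1. Hence \(y\) is constant.

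This step does not use the reification or the coercion of the new type, so it is available when these are defined.

\emph{Step 3: the construction respects \textup{(b)} and \textup{(c)}.} By Steps 1 and 2, each box or line of parameters that occurs is constant in the model exactly when it is constant in the syntax. Truth in the model and in the syntax also agree for cofibrations. A disjunction that holds at a stage has a true disjunct, by \((*)\). Hence the constants of \(\Cond\) preserve (c), and Remark~\ref{rem:sieves} shows that every use of \(\cert\) or \(\up\) has the sieve \(\partial h\).

Each parameter of such an \(h\) either comes from a spine that satisfies (b), or carries evidence. In the second case all its instances carry evidence, by reflection of variables, and so they are normal by reification. For the recursive arguments of a generator of an inductive type, this reification is the recursive call.

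\emph{Step 4: the new structures satisfy the second part of \textup{(d)}.} The construction is natural. So it suffices to consider a type former or a reflected spine, with form \(h\) at \((\Psi,i)\), such that the type \(|h|\) is constant in \(i\).

If \(h\) is reducible, then the new structure is one of the given structures \(T\), \(B(k)\) or \(X\), and this is constant by (d). If \(h\) is irreducible, then it is constant by Corollary~\ref{cor:const}. By Step~1 all inputs of the construction are then constant, and by naturality so is its output.

We have obtained a second model over the syntax. Variables satisfy (b), so every term has evidence in it, and therefore a certificate.
\end{proof}

\begin{corollary}[Canonicity]\label{cor:canon}
At a stage without term variables, every term of type \(\NN\) is equal to a unique numeral.
\end{corollary}
\begin{proof}
We use induction on the rank. There are no spines at such a stage. An irreducible form of an element determines an irreducible form of its type, which is \(\NN\) by Theorem~\ref{thm:unique}. So the irreducible form of our term is zero, a successor, or a mean \(\mu^\sigma u\).

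In the last case, on each face of the cofibration of \(\sigma\), the term \(u(k)\) for a fresh \(k\) is a numeral by the induction hypothesis. Then \(u\) is constant, which contradicts irreducibility. So the term is a numeral. Distinct numerals are unequal by Theorem~\ref{thm:unique}.
\end{proof}

\begin{theorem}[Decidability]\label{thm:decide}
Definitional equality is decidable in every context, and so is type checking of fully annotated plain terms.
\end{theorem}
\begin{proof}
At a stage we can find, by search, the De Morgan expression of an interval element and the face formula of a cofibration. So equality of these elements, and truth of cofibrations, are decidable. By splitting each cofibration into its faces, we can effectively cover any context by finitely many stages. Hence it suffices to decide equality at stages. For the same reason, two parameters of the same sort are equal if their corresponding instances are.

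Equality is recursively enumerable, so we have to enumerate the unequal pairs. The \emph{shape} of a form is what remains when its parameters are erased. Given the shape, the sort of each parameter is determined by the earlier ones. We define three notions by simultaneous induction.
\begin{itemize}
\item Two terms of the same sort are \emph{apart} if they have stuck forms that have different shapes, or the same shape and apart lists of parameters. Two such lists are apart if they are equal before some position, and the parameters at that position have corresponding instances that are apart terms, distinct interval elements or distinct cofibrations.
\item A form is \emph{stuck} if each of the finitely many propositions that would make it reducible by Definition~\ref{def:red} is refuted.
\item A cofibration is \emph{refuted} if its face formula is not \(\top\). Constancy of a box, of a line of parameters or of a spine is refuted if its parameters are apart from those of the constant one with the same value at \(0\). A condition is refuted according to a form of it: for \(\cof\) and \(\const\) we refute the named proposition, for \(\wedge\) one conjunct, for \(\vee\) both disjuncts, and for \(\forall\) one instance.
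\end{itemize}
These rules are finitary and their side conditions are recursively enumerable. So apartness is recursively enumerable.

The rules are sound. By induction, refuted propositions fail, stuck forms are irreducible, and apart terms are unequal, where the last claim uses Theorem~\ref{thm:unique}.

For completeness we prove by induction on \(\alpha\) that, for terms of rank at most \(\alpha\), irreducible forms are stuck, conditions that fail are refuted, and unequal terms are apart. Consider the irreducible forms of such terms. Each proposition that has to be refuted is built from cofibrations, from conditions that are instances of their parameters, and from constancy statements about their parameters. The instances of a constant box or line with the same value at \(0\) are instances of the original one. So all terms involved have smaller rank, and the first two claims follow from the induction hypothesis. Unequal terms have different irreducible forms. These differ in shape or in a first parameter, and in the second case two corresponding instances are unequal. The third claim follows.

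By Theorem~\ref{thm:normal} every term has a rank, so inequality coincides with apartness, and equality is decidable. Finally, a fully annotated plain term is checked by recursion on its structure, and this only requires deciding equations and cofibrations in contexts.
\end{proof}

Theorem~\ref{thm:main} follows from the laws \eqref{law:C} and \eqref{law:M}, Proposition~\ref{prop:J}, Corollary~\ref{cor:canon} and Theorem~\ref{thm:decide}.

\section{Conclusion}

Computing with univalence does not force path types to be axiomatic. Once homogeneous composition is generalised to means, regularity is preserved by the type formers and by a whole hierarchy of univalent universes, and the resulting theory has canonicity and decidable equality.

Some questions remain. Our decision procedure is a search, and we have proved neither complexity bounds nor strong normalisation of a rewriting system. We do not claim that the side conditions of the auxiliary operations are decidable; users need not write these operations, and the computation rules maintain their side conditions. RCTT changes the computation rules of \cite{CCHM} instead of adding to them. Finally, we have treated the circle and propositional truncation, but not a general schema of higher inductive types.

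\appendix

\section{Rules for the standard type formers}\label{app:rules}

Each \(\UU_n\) is closed under the type formers below, except that \(\Lift\) maps \(\UU_n\) to \(\UU_{n+1}\). In a rule for \(\coe\), all parameters depend on the variable \(i\) along which we coerce. In a rule for \(\mu^\sigma\), the box \(u\) is admissible.

\subsection{\texorpdfstring{\(\Pi\)-, \(\Sigma\)-, path and lift types}{Pi-, Sigma-, path and lift types}}

The elements of \(\Pi(A,B)\) and \(\Sigma(A,B)\) are isomorphic to the dependent product and the dependent sum of the framework. Those of \(\Path_A(a_0,a_1)\), for a line of types \(A\), are isomorphic to the dependent lines from \(a_0\) to \(a_1\). The Kan operations are:
\begin{align*}
\Pi:&& (\mu^\sigma u)(x)&=\mu^\sigma k.\,u(k)(x),&
\coe(g)(x)&=\coe_{i.B(i,\,\coe_A^{1\to i}x)}\,g(\coe_A^{1\to0}x),\\
\Sigma:&& \mu^\sigma(u_1,u_2)&=(\mu^\sigma u_1,\tilde\mu^\sigma(u_1,u_2)),&
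\coe(a,b)&=(\coe_Aa,\ \coe_{i.B(i,\,\coe_A^{0\to i}a)}\,b),\\
\Path:&& (\mu^\sigma u)(j)&=\mu^\sigma k.\,u(k)(j),&
\coe(p)(j)&=\com_{i.A(i,j)}^{j=0\vee j=1}(p(j);[a_0,a_1]).
\end{align*}
The mean of a box of paths has the right ends because the mean of a constant box is its value. There is an isomorphism \(\mathsf{lower}:\El(\Lift\,A)\cong\El\,A\), and it commutes with the Kan operations.

\subsection{Glue types}

An equivalence \(w:T\simeq A\) is a function together with, for each \(a:A\), a centre of the fibre \(\Sigma_{t:T}(a\pto w(t))\) and a path from this centre to each element of the fibre. Let \(A\) be a type, and let \(T\) and \(w:T\simeq A\) be defined on \(\varphi\). The elements of \(\Glue(\varphi,T,w,A)\) are isomorphic to the pairs \((t,a)\), where \(a:A\), and \(t:T\) is defined on \(\varphi\) and satisfies \(w(t)=a\). The second projection is \(\unglue\). On \(\varphi\), the type equals \(T\) and the isomorphism is \(t\mapsto(t,w(t))\). Means are given by
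\[\mu^\sigma u=\big(\mu_T^\sigma u,\ \hcom^\varphi(\mu^\sigma(\unglue\circ u);\nat(w,u))\big).\]

To coerce \((t,a)\), we proceed in three steps.
\begin{enumerate}
\item On \(\forall\varphi\), let \(\bar t(i):=\coe_T^{0\to i}t\). Put \(a':=\com_A^{\forall\varphi}(a;\ \lambda i.\,w(i)(\bar t(i)))\).
\item On \(\varphi(1)\), let \(c\) be the centre of the fibre of \(w(1)\) over \(a'\). On \(\forall\varphi\) this fibre contains \((\bar t(1),\refl)\), and we have a path \(\gamma\) from \(c\) to that element. Put \((t',p):=\hcom^{\forall\varphi}(c;\gamma)\).
\item The rule is \(\coe(t,a)=(t',\hcom^{\varphi(1)}(a';p))\).
\end{enumerate}

\begin{lemma}\label{lem:standard}
Suppose that the Kan operations of the constituent types satisfy \eqref{law:C} and \eqref{law:M}. Then the formulas above for \(\mu^\sigma u\) equal \(u(k)\) for good \(k\), and the formulas for \(\coe\) are the identity on constant lines of parameters. For \(\Glue\), the mean agrees with that of \(T\) on \(\varphi\), and the coercion agrees with that of \(T\) on \(\forall\varphi\).
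\end{lemma}
\begin{proof}
For \(\Pi\), \(\Sigma\), \(\Path\) and \(\Lift\), a good point for \(u\) is good for each box on the right-hand side, so \eqref{law:M} and Lemma~\ref{lem:basic} apply. If the parameters are constant, then the inner coercions are identities. Hence the outer lines and boxes are constant as well.

For \(\Glue\), if \(k\) is good then \(\nat(w,u)\) is constant. So the second component of the mean is \(\unglue\,u(k)\), and the first is \(u(k)\). On \(\varphi\), a pair is equal to its first component, which is the mean in \(T\).

On \(\forall\varphi\) we have \((t',p)=(\bar t(1),\refl)\), so the coercion is that of \(T\). If the parameters are constant, then \(\bar t\) is constant and \(a'=a\). Moreover \(\varphi(1)=\forall\varphi\), so \(t'=t\) and \(p\) is constant. The result is therefore \((t,a)\).
\end{proof}

\subsection{Inductive types}

The type \(\NN\) has the constructors zero and successor. The circle \(\mathsf S^1\) has the constructors \(\mathsf{base}\) and \(\mathsf{loop}(r)\) for \(r:\II\), with \(\mathsf{loop}(0)=\mathsf{loop}(1)=\mathsf{base}\). These two types and the universes have no parameters, so their coercions are determined by \eqref{law:C}.

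The truncation \(\|A\|\) has the constructors \(\mathsf{tr}(a)\) for \(a:A\), and \(\mathsf{sq}(x,y,r)\) for \(x,y:\|A\|\) and \(r:\II\), with \(\mathsf{sq}(x,y,0)=x\) and \(\mathsf{sq}(x,y,1)=y\). Its coercion satisfies \eqref{eq:indmean} and
\[\coe(\mathsf{tr}(a))=\mathsf{tr}(\coe_Aa),\qquad \coe(\mathsf{sq}(x,y,r))=\mathsf{sq}(\coe\,x,\coe\,y,r).\]
The eliminators of all inductive types are as described in Section~\ref{sec:means}, with motives in any universe.

\end{document}
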